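# Nesterenko's theorem for Drinfeld quasi-modular forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Bosser and Pellarin that, at every point $z$ of the Drinfeld upper half-plane, at least three of the numbers $u(z),E(z),g(z),h(z)$ are algebraically independent over $\mathbb F_q(\theta)$. We also prove multiplicity estimates of optimal order for these functions.

## 1. Introduction

Let $A=\mathbb F_q[\theta]$, $K=\mathbb F_q(\theta)$ and $K_\infty=\mathbb F_q((1/\theta))$. Let $C$ be the completion of an algebraic closure of $K_\infty$, with $|\theta|=q$, and let $\Omega=C\setminus K_\infty$. Logarithms are to base $q$.

The Carlitz exponential is $\exp_C(x)=\sum_i x^{q^i}/d_i$, where $d_i$ is the product of the monic polynomials of degree $i$. Its kernel is $\pi A$, where $\pi$ is the Carlitz period. Put $u(z)=1/\exp_C(\pi z)$. Let $g,h$ be Gekeler's modular forms of weights $q-1,q+1$, and $E$ his false Eisenstein series of weight $2$ [Ge].

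**Theorem 1.** For every prime power $q$ and every $z\in\Omega$,
$$\operatorname{trdeg}_K K\big(u(z),E(z),g(z),h(z)\big)\ge 3 .$$

This is the analogue of Nesterenko's theorem [Ne]. It was conjectured by Bosser and Pellarin [BP1, Introduction].

**Corollary 2.** Let $j=-g^{q+1}/h^{q-1}$.

1. If $u(z)$ is algebraic over $K$, then $E(z),g(z),h(z)$ are algebraically independent over $K$.
2. If $j(z)$ is algebraic over $K$, then $u(z),E(z),h(z)$ are algebraically independent over $K$.
3. Let $\zeta\in\mathbb F_{q^2}\setminus\mathbb F_q$, and let $\pi_2$ be the Carlitz period of $\mathbb F_{q^2}[\theta]$. Then $\pi,\ \exp_C(\zeta\pi),\ \pi_2$ are algebraically independent over $K$.

Part 3 corresponds to the classical independence of $\pi,e^\pi,\Gamma(1/4)$.

Write $\operatorname{ord}$ for the order of a power series in $u$.

**Theorem 3.** There is a constant $c(q)$ such that every nonzero $P\in C[x_0,\dots,x_3]$ of degree at most $N$ satisfies
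$$\operatorname{ord}P(u,E,g,h)\le c(q)N^4 .$$

The exponent $4$ is optimal, by linear algebra.

**Theorem 4.** If $f\in C[E,g,h]$ is nonzero, isobaric of weight $w$, and of degree at most $l$ in $E$, with $l\ge1$, then $\operatorname{ord}f\le 2lw$.

### Previous results

To my knowledge, the best earlier results are the following.

- Ably, Denis and Recher [ADR] proved that $u(z)$ and $j(z)$ are not both algebraic.
- When $j(z)$ is algebraic, the relations among $E(z),g(z),h(z)$ are governed by the theorems on periods and quasi-periods of Thiery [Th] and Chang–Papanikolas [CPa]. These do not involve $u(z)$.
- Pellarin [Pe] proved $\operatorname{ord}f\le16q^3(3+2q)^2lw$ when $w\gg_q l^{5/2}$. Bosser and Pellarin [BP3] removed the restriction at the cost of a logarithmic factor. Theorem 4 gives the bound $O(lw)$ conjectured in [BP2]. These earlier estimates do not allow the variable $u$ in the polynomial.
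- Binyamini, Novikov and Saettone [BNS] recently proved an Ax–Schanuel theorem for $E,g,h$ when $q$ is odd. It concerns functions rather than values.

### Method

Pellarin [Pe] identifies two obstacles to adapting Nesterenko's proof. Hyperderivatives do not seem to yield a multiplicity estimate, and the $u$-expansion coefficients grow exponentially.

Our viewpoint is related to that of Movasati [Mo]. In characteristic zero, he treats quasi-modular forms as polynomial functions on an algebraic quotient of a space of period matrices. Hecke operators come from left multiplication on that space, and a Borel group acts algebraically on the right. Both structures have analogues on the Drinfeld counterpart $\operatorname{Spec}C[E,g,h]$. A Hecke correspondence replaces the derivation in the multiplicity estimate (§§3–5). The Borel action controls the heights of hyperderivatives (§6).

For the second obstacle, we bound only the first nonzero coefficient of a series, using a Schwarz lemma on domains that exhaust $\Omega$ (§7). A counting argument then replaces Philippon's criterion (§8).

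The overall plan is Nesterenko's. Multiplicity estimates based on a functional equation are familiar from Mahler's method [Ni]. The comparison of Hilbert functions in §4 adapts an idea of Amoroso and Viada [AV]. The use of local multiplicities in §5 is in the spirit of Binyamini [Bi].

## 2. Standard facts

Facts (a), (b), (c) and (e) are from [Ge, §§5–10]. Fact (d) is from [BP1, Theorems 1 and 2 and the Introduction].

**(a)** For $\gamma=\begin{pmatrix}a&b\\c&d\end{pmatrix}\in GL_2(A)$ and $J=cz+d$,
$$g(\gamma z)=J^{q-1}g(z),\qquad h(\gamma z)=\frac{J^{q+1}}{\det\gamma}h(z),\qquad E(\gamma z)=\frac{J^2}{\det\gamma}\Big(E(z)-\frac c{\pi J}\Big).$$

**(b)** The expansions $E=u+\cdots$, $g=1+\cdots$ and $h=-u+\cdots$ lie in $A[[u]]$. Moreover
$$u=\frac1\pi\sum_{a\in A}\frac1{z+a},\qquad E=\sum_{a\text{ monic}}a\,u(az),\qquad g=1-(\theta^q-\theta)\sum_{a\text{ monic}}u(az)^{q-1},$$
and $u(\theta z)=u^q/(1+\theta u^{q-1})$.

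**(c)** The exponential of the lattice $\Lambda_z=\pi(Az+A)$ satisfies $e(\theta x)=\theta e(x)+g(z)e(x)^q+\Delta(z)e(x)^{q^2}$, where $\Delta=-h^{q-1}$.

**(d)** The functions $E,g,h$ are algebraically independent over $C$. Define hyperderivatives by $f(z-\varepsilon/\pi)=\sum_n D_nf(z)\varepsilon^n$. Then $D_n$ preserves $K[E,g,h]$ and raises weights by $2n$. We have
$$D_1u=u^2,\qquad D_1E=E^2,\qquad D_1g=-Eg-h,\qquad D_1h=Eh.$$

**(e)** Put $|z|_i=\inf_{a\in K_\infty}|z-a|$ and $\Omega_k=\{z:|z|_i\ge q^{1-k}\}$. The function $u$ identifies $A\backslash\Omega_0$ with a punctured disc $0<|u|\le\rho$. Thus an $A$-periodic holomorphic function on $\Omega$ that is bounded as $|z|_i\to\infty$ is given on $\Omega_0$ by a power series in $u$ converging for $|u|\le\rho$.

Since $|\pi|>1$, (b) gives $|u(z)|<1/|z|_i$. Hence $\rho<1/q$, and
$$|u(\theta z)|=|u(z)|^q\qquad(z\in\Omega_0).\tag{1}$$

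**Lemma 2.1.** The functions $u,E,g,h$ are algebraically independent over $C$.

*Proof.* Suppose that $\sum_iP_i(E,g,h)\exp_C(\pi z)^i=0$ on $\Omega$. Fix $z$. For $a\in A$ put $y=z/(az+1)$, so that $az+1=z/y$ and $a=1/y-1/z$.

By (a), $P_i(E,g,h)(y)=r_i(y)$ for Laurent polynomials $r_i$ independent of $a$. The function $\sum r_i(y)\exp_C(\pi y)^i$ vanishes on a sequence tending to $0$, so it vanishes identically. Since $\exp_C$ is a transcendental function, all $r_i$ are zero.

Taking $a=0$ gives $P_i(E,g,h)(z)=0$. As $z$ was arbitrary, (d) gives $P_i=0$. ∎

Because $\Omega$ is connected, the $u$-expansions are algebraically independent too.

## 3. The Hecke correspondence

**Lemma 3.1.** There is a series $s\in1+uC[[u]]$ such that $s^{q+1}-gs^q-\theta^qh^{q-1}=0$ and
$$E(\theta z)=\frac{E+h/s}{\theta},\qquad g(\theta z)=s-\frac{\theta h^{q-1}}{s^q},\qquad h(\theta z)=\frac{h^q}{s^{q+1}} .$$

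*Proof.* Both inclusions $\theta\Lambda_z\subset\Lambda_{\theta z}\subset\Lambda_z$ have index $q$. So the exponentials $e$ of $\Lambda_z$ and $e'$ of $\Lambda_{\theta z}$ satisfy
$$e(x)=e'(x)+t\,e'(x)^q,\qquad e'(\theta x)=\theta e(x)+s\,e(x)^q$$
for some $s=s(z)$ and $t=t(z)$. Composing in both orders and using (c), we get
$$g=s+\theta^qt,\qquad\Delta=ts^q,\qquad g(\theta z)=s+\theta t,\qquad\Delta(\theta z)=st^q.$$

The first and third equations show that $s\in1+uC[[u]]$. The second gives $t=-h^{q-1}/s^q$. This yields the equation for $s$ and the formula for $g(\theta z)$. The fourth gives the formula for $h(\theta z)$ up to a factor in $\mathbb F_q^\times$, and the leading coefficients show that this factor is $1$.

From $D_1\Delta=-E\Delta$ we get $D_1t=-Et$. Hence $D_1s=D_1g+\theta^qEt=-Es-h$. The logarithmic derivative of the formula for $h(\theta z)$ now gives $\theta E(\theta z)=-D_1s/s=E+h/s$. ∎

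Let $Y\subset\mathbb A^5$ be the hypersurface
$$s^{q+1}-x_2s^q-\theta^qx_3^{q-1}=0\tag{2}$$
in the coordinates $x_0,\dots,x_3,s$. The projection $\mathrm{pr}:Y\to\mathbb A^4$ that forgets $s$ is finite and flat.

The open set $Y^\circ=\{s(1+\theta x_0^{q-1})\ne0\}\subset Y$ is smooth, with coordinates $x_0,x_1,s,x_3$. Define $\tau:Y^\circ\to\mathbb A^4$ by
$$\tau=\Big(\frac{x_0^q}{1+\theta x_0^{q-1}},\ \frac{x_1+x_3/s}\theta,\ s-\frac{\theta x_3^{q-1}}{s^q},\ \frac{x_3^q}{s^{q+1}}\Big).$$
Over a point $(x_0',\dots,x_3')$ one has $s(s-x_2')^q=\theta^q(x_3')^{q-1}$. It follows that the fibres of $\tau$ are finite, of bounded size. Since source and target are smooth of the same dimension, $\tau$ is flat.

The Jacobian of $\tau$ is a unit times $(x_0x_3)^{2q-2}$. Therefore $\tau$ is étale over the complement of
$$\Sigma=\{x_0x_3=0\}\subset\mathbb A^4 .$$

For a regular function $f$ on $\mathbb A^4$ or on $Y^\circ$, let $\operatorname{ord}f$ be its order after substituting the series $(u,E,g,h)$ or $(u,E,g,h,s)$. Lemma 3.1 gives
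$$\operatorname{ord}(f\circ\mathrm{pr})=\operatorname{ord}f,\qquad\operatorname{ord}(f\circ\tau)=q\operatorname{ord}f.\tag{3}$$

The next proof shows the mechanism in codimension one.

**Proof of Theorem 4.** The irreducible factors of $f$ are isobaric, and order and weight are additive. An isobaric polynomial in $g,h$ of weight $w'$ has order at most $w'/(q+1)$, because its monomials have distinct orders. So we may assume that $f$ is irreducible, of degree exactly $l\ge1$ in $E$. Put $\nu=\operatorname{ord}f$ and
$$F_1(x,y)=f\big(x,\,1-\theta^qy^{q-1},\,y\big),\qquad F_2(x,y)=f\big((x+y)/\theta,\,1-\theta y^{q-1},\,y^q\big).$$
Both polynomials have degree $l$ in $x$ and degree at most $w$ in $y$.

Let $\lambda=s^{1/(q-1)}\in1+uC[[u]]$. Along the formal curve $(x,y)=(E/\lambda^2,h/\lambda^{q+1})$, the orders of $y,F_1,F_2$ are $1,\nu,q\nu$, by Lemma 3.1.

Now treat $\lambda$ as a variable. The map
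$$(\lambda,x,y)\mapsto\big(\lambda^2(x+y)/\theta,\ \lambda^{q-1}(1-\theta y^{q-1}),\ \lambda^{q+1}y^q\big)$$
is étale where $\lambda y\ne0$, and it pulls $f$ back to $\lambda^wF_2$. So $F_2$ has no repeated factor other than possibly $y$. Also $y\nmid F_1$, because $h\nmid f$.

Hence $F_3=F_2/\gcd(F_1,F_2)$ is coprime to $F_1$, and its order is at least $q\nu-\nu\ge\nu$. The resultant $\operatorname{Res}_x(F_1,F_3)$ is a nonzero polynomial in $y$ of degree at most $2lw$. It lies in the ideal $(F_1,F_3)$, so its order is at least $\nu$. Thus $\nu\le2lw$. ∎

## 4. Separating two varieties

For a closed set $X\subset\mathbb A^m$ over $C$, let $\mathrm{HF}(X,\nu)$ be the dimension of the space of functions on $X$ given by polynomials of degree at most $\nu$. For irreducible $X$, let $\delta(X)$ be the least $\delta\ge1$ such that $X$ is a component of the zero set of a family of polynomials of degree at most $\delta$.

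The following bounds are due to Chardin [Ch] and Chardin–Philippon [CPh]. We include proofs to show that the characteristic plays no role.

**Lemma 4.1.** Let $X\subset\mathbb A^m$ be closed, of pure dimension $d$.

1. $\mathrm{HF}(X,\nu)\le\deg X\binom{\nu+d}d$.
2. If $X$ is a union of components of the zero set of a family of polynomials of degree at most $\delta$, then $\mathrm{HF}(X,\nu)\ge\deg X\binom{\nu-m\delta+d}d$ for $\nu\ge m\delta$.

*Proof.* (1) We prove the same bound for $h^0(\tilde X,\mathcal O(\nu))$, where $\tilde X$ is the normalization of the projective closure. This is clear for $d=0$. For $d>0$, a general hyperplane pulls back to a reduced divisor on $\tilde X$, birational to the hyperplane section. By induction,
$$h^0(\tilde X,\mathcal O(\nu))-h^0(\tilde X,\mathcal O(\nu-1))\le\deg X\tbinom{\nu+d-1}{d-1}.$$
Sum these inequalities, using $h^0(\tilde X,\mathcal O(-1))=0$.

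(2) Put $r=m-d$; the case $r=0$ is trivial. Take $r$ general linear combinations $f_1,\dots,f_r$ of the family. The components of $X$ are still components of their zero set. Choose general linear coordinates $t_1,\dots,t_d,y_1,\dots,y_r$, and put $F=C(t)$. The generic fibre of $X$ over $t$-space has a coordinate algebra $B_0$ of dimension $\deg X$ over $F$.

It suffices to show that polynomials in $y$ of degree at most $r\delta$ span $B_0$. Indeed, we can then choose a basis of such monomials and multiply it by all monomials in $t$ of degree at most $\nu-m\delta$.

Let $B$ be the product of the local rings of $\overline F[y]/(f_1,\dots,f_r)$ at its isolated points. It is a quotient of $\overline F[y]$, and it surjects onto $B_0\otimes_F\overline F$. Write
$$f_i(y)-f_i(y')=\sum_ja_{ij}(y,y')(y_j-y_j'),\qquad\Theta=\det(a_{ij}),$$
with $\deg a_{ij}<\delta$. By Cramer's rule, $(y_j-y'_j)\Theta=0$ in $B\otimes B$. So the map
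$$B^*\to B,\qquad\ell\mapsto(1\otimes\ell)\Theta,$$
from the dual vector space is $B$-linear.

The minimal submodules of $B^*$ are spanned by the evaluations at the isolated points $a$. The image $\Theta(y,a)$ of such an evaluation generates the socle of the local complete intersection $B_a$ (Wiebe's theorem, see [BH, §2.3]), so it is nonzero. The map is therefore injective, hence surjective. Its image consists of classes of polynomials of degree at most $r\delta$. ∎

**Lemma 4.2.** Let $V\subset\mathbb A^m$ be irreducible and let $N,L\ge1$. Let $Z_j$ be the common zero set of the polynomials of degree at most $L^jN$ that vanish on $V$. If $W\subset Z_{m+1}$ is irreducible, there are $j\le m$ and a component $X$ of $Z_j$ with $W\subset X\subset Z_{j+1}$.

*Proof.* Choose components $X_j$ of $Z_j$ with $W\subset X_{m+1}\subset\dots\subset X_0$. Two consecutive ones have the same dimension, so they are equal. ∎

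**Lemma 4.3.** Given $m$ and $\eta\ge1$, there is a constant $c$ with the following property. Let $V\ne W$ be irreducible subvarieties of $\mathbb A^m$ of the same dimension, with $\delta(V),\delta(W)\le N$ and $\deg V\le\eta\deg W$. Then some polynomial of degree at most $cN$ vanishes on $V$ but not on $W$.

*Proof.* Let $d=\dim V$, and let $L$ be a large integer depending on $m$ and $\eta$. Suppose that the conclusion fails for $c=L^{m+1}$. Take $j$ and $X$ from Lemma 4.2, and put $\nu=L^jN$. Every polynomial of degree at most $L\nu$ that vanishes on $V$ vanishes on $X$. Therefore
$$\mathrm{HF}(V\cup X,L\nu)=\mathrm{HF}(V,L\nu)\le\deg V\tbinom{L\nu+d}d.\tag{4}$$

Suppose that $\dim X=d$. Then $X=W$, and both $V$ and $W$ are components of $Z_j$. By Lemma 4.1(2), the left side of (4) is at least
$$(1+1/\eta)(1-m/L)^d\deg V\tbinom{L\nu+d}d .$$
This contradicts (4) for large $L$.

Suppose that $d'=\dim X>d$. Cutting $X$ successively by $d'-d$ of the equations for $W$ gives $\deg W\le N^{d'-d}\deg X$. By Lemma 4.1(2),
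$$\mathrm{HF}(X,L\nu)\ge\deg X\,\frac{((L-m)\nu)^{d'}}{d'!}\ge\frac{(L-m)^{d+1}}{\eta\,m!}\,\nu^d\deg V .$$
The right side of (4) is at most $(L+m)^d\nu^d\deg V$. This is again a contradiction for large $L$. ∎

## 5. The multiplicity estimate

Constants in this section depend only on $q$. For an irreducible $X\subsetneq\mathbb A^4$ with ideal $\mathfrak p_X$, put
$$\operatorname{ord}X=\min\{\operatorname{ord}f:f\in\mathfrak p_X\}.$$
This is finite by Lemma 2.1. If $V\subset X$, then $\operatorname{ord}V\le\operatorname{ord}X$.

**Proposition 5.1.** There is an integer $L$ with the following property. For every irreducible $X\subsetneq\mathbb A^4$ not contained in $\Sigma$, there is a polynomial $Q\notin\mathfrak p_X$ with
$$\deg Q\le L\,\delta(X),\qquad\operatorname{ord}Q\ge\operatorname{ord}X .$$

*Proof.* Let $W_b$ be the components of $\mathrm{pr}^{-1}X$. Let $V_a$ be the closures in $Y$ of those components of $\tau^{-1}X$ that are not contained in $\mathrm{pr}^{-1}X$.

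Both maps are flat, with finite fibres of bounded size. So there are boundedly many $V_a$ and $W_b$, and each has dimension $\dim X$ and dominates $X$ under the relevant map. Each such variety $Z$ satisfies
$$c^{-1}\deg X\le\deg Z\le c\deg X,\qquad\delta(Z)\le c\,\delta(X).$$
For the degree bounds, intersect the closed graph of the map with $\mathbb A^5\times X$ and with $Z\times\mathbb A^4$. Then apply Bézout's inequality and the fact that linear projections do not increase degree. For the last bound, pull back the equations for $X$, clear denominators, and add equation (2).

Lemma 4.3 gives polynomials $Q_{ab}$ of degree $O(\delta(X))$ that vanish on $V_a$ but not on $W_b$. Let $Q_1$ be a general linear combination, over $b$, of the products $\prod_aQ_{ab}$. It vanishes on every $V_a$, and it vanishes identically on no $W_b$.

The scheme $\tau^{-1}X$ is reduced. Indeed, by flatness its coordinate ring embeds in that of its generic fibre over $X$, and this fibre is étale because $X\not\subset\Sigma$.

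Choose $f\in\mathfrak p_X$ with $\operatorname{ord}f=\operatorname{ord}X$. The function $(f\circ\mathrm{pr})\,Q_1$ vanishes on every component of $\tau^{-1}X$. So it lies in the ideal generated by the functions $f'\circ\tau$ with $f'\in\mathfrak p_X$. By (3),
$$\operatorname{ord}X+\operatorname{ord}Q_1\ge q\operatorname{ord}X .$$
Thus $\operatorname{ord}Q_1\ge\operatorname{ord}X$.

Let $Q$ be the resultant with respect to $s$ of $Q_1$ and the monic polynomial (2). Its degree is $O(\delta(X))$. It is divisible by $Q_1$ on $Y$, so $\operatorname{ord}Q\ge\operatorname{ord}X$. Finally, $Q_1$ has no zero above a general point of $X$, so $Q\notin\mathfrak p_X$. ∎

**Proof of Theorem 3.** We may assume that $N\ge1$ and $\operatorname{ord}P>0$. Let $S$ be the completed local ring of $\mathbb A^4$ at $o=(0,0,1,0)$, and put
$$I=\big(x_1-E(x_0),\ x_2-g(x_0),\ x_3-h(x_0)\big)\subset S .$$
Here $E,g,h$ denote the $u$-expansions, so $S/I=C[[u]]$.

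For an irreducible $V\subsetneq\mathbb A^4$ through $o$, let $\mu(V)$ be the Hilbert–Samuel multiplicity of $I$ on $S/\mathfrak p_VS$. It is defined because $\operatorname{ord}V$ is finite. Put $\mu(V)=0$ if $o\notin V$.

With $L$ as in Proposition 5.1, we claim that every irreducible $V\subset\{P=0\}$ satisfies
$$\mu(V)\le(L^5N)^{\dim V}\deg V.\tag{5}$$
We argue by induction on $\dim V$, and may assume that $o\in V$.

If $V\subset\Sigma$, then $\operatorname{ord}V=1$, because $u$ and $h$ have order one. So $I$ generates the maximal ideal of $S/\mathfrak p_VS$, and $\mu(V)=\operatorname{mult}_oV\le\deg V$. This includes the case $V=\{o\}$.

Suppose that $V\not\subset\Sigma$. Lemma 4.2 with $W=V$ gives $j\le4$ and an irreducible $X$ such that:

- $V\subset X\subset\{P=0\}$ and $\delta(X)\le L^jN$;
- every polynomial of degree at most $L^{j+1}N$ that vanishes on $V$ vanishes on $X$.

The polynomial $Q$ that Proposition 5.1 gives for $X$ therefore satisfies
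$$\deg Q\le L^5N,\qquad Q\notin\mathfrak p_V,\qquad\operatorname{ord}Q\ge\operatorname{ord}V .$$

Put $B=S/\mathfrak p_VS$. The last inequality says that $Q\in IB$. Multiplication by $Q$ thus gives an exact sequence
$$B/I^{n-1}B\to B/I^nB\to B/(I^nB+QB)\to0 .$$
Comparing lengths as $n\to\infty$ shows that the multiplicity of $I$ on $B/QB$ is at least $\mu(V)$.

Let $\sum m_iV_i$ be the divisor of $Q$ on $V$. By additivity of multiplicities, the induction hypothesis and Bézout's theorem,
$$\mu(V)\le\sum m_i\,\mu(V_i)\le(L^5N)^{\dim V-1}\deg Q\,\deg V .$$
This proves (5).

The three generators of $I$ form a system of parameters of the Cohen–Macaulay ring $S/PS$. So the multiplicity of $I$ on that ring equals the length of $S/(I+PS)$, which is $\operatorname{ord}P$. Applying (5) to the components of the divisor of $P$ gives $\operatorname{ord}P\le L^{15}N^4$. ∎

## 6. Heights of hyperderivatives

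For a polynomial $P$ over $K$, let $|P|$ be the largest absolute value of a coefficient. For a monic prime $\wp\in A$, let $v_\wp(P)$ be the least $\wp$-adic valuation of a coefficient.

**Lemma 6.1.** For $f\in\{u,E,g,h\}$ and $n\ge0$, we have $D_nf=R_n(u,E,g,h)$, where $R_n$ is a polynomial over $K$ with
$$\deg R_n\le c(n+1),\qquad\log|R_n|\le c(n+1),\qquad v_\wp(R_n)\ge-\frac n{|\wp|-1}\quad\text{for all }\wp.$$
The constant $c$ depends only on $q$.

*Proof.* Counting monic multiples of the powers of $\wp$ gives $v_\wp(d_i)\le q^i/(|\wp|-1)$. Also $|d_i|\ge1$. The case $f=u$ now follows from
$$u(z-\varepsilon/\pi)=\frac u{1-u\exp_C(\varepsilon)} .$$

Let $f\in\{E,g,h\}$ have weight $w$. By (d), $R_n\in K[x_1,x_2,x_3]$ is isobaric of weight $w+2n$. This gives the degree bound.

Put $\epsilon_E=1$, $\epsilon_g=\epsilon_h=0$ and $\varepsilon'=\varepsilon/(1-\xi\varepsilon)$. We claim that, in $K[\xi][[u,\varepsilon]]$,
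$$\sum_nR_n(E+\xi,g,h)\,\varepsilon^n=(1-\xi\varepsilon)^{-w}\Big[f\Big(\frac u{1-u\exp_C(\varepsilon')}\Big)+\epsilon_f\,\xi(1-\xi\varepsilon)\Big],\tag{6}$$
where $f$ on the right denotes the $u$-expansion. This describes how the Taylor series moves under the unipotent action $E\mapsto E+\xi$.

To prove (6), take $\gamma\in SL_2(A)$ with bottom row $(1,d)$, and put $J=z+d$ and $\xi=-1/(\pi J)$. Then
$$\gamma z-\frac\varepsilon{\pi J^2}=\gamma\Big(z-\frac{\varepsilon'}\pi\Big),\qquad z-\frac{\varepsilon'}\pi+d=\frac J{1-\xi\varepsilon}.$$
Apply $f$ to the first equality, use (a) on both sides, and divide by $J^w$. This gives (6) for this value of $\xi$, when $|u|$ is small. For fixed $z$ there are infinitely many such values. Each coefficient of $\varepsilon^n$ is a polynomial in $\xi$, so (6) holds identically.

*Finite places.* On the right of (6), the coefficient of $\varepsilon^n$ has valuation at least $-n/(|\wp|-1)$. Since $E\in A[[u]]$, substituting $\xi-E$ for $\xi$ gives the same bound for $R_n(\xi,g,h)$.

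A monomial $x_1^ax_2^bx_3^i$ of $R_n$ is determined by $(a,i)$, and
$$\xi^ag^bh^i\in\xi^a(-u)^i\big(1+uA[[u]]\big).$$
Induction on $i$ therefore gives the bound for the coefficients of $R_n$.

*The infinite place.* Use the Gauss norm with $\|u\|=\|\varepsilon\|=r$ and $\|\xi\|=1$. Choose $0<r<1$ so small that $\|E\|<1$, $\|g-1\|<1$ and $\|h+u\|<r$.

The right side of (6) has norm at most $1$. So $\|R_n(\xi,g,h)\|\le r^{-n}$. Each $\xi^ag^bh^i$ differs from $\xi^a(-u)^i$ by a series of smaller norm. Hence the corresponding coefficient of $R_n$ has absolute value at most $r^{-n-i}\le r^{-3n-w}$. ∎

**Corollary 6.2.** Let $P\in A[x_0,\dots,x_3]$ have $\deg P\le N$ and $\log|P|\le H$, and put $F=P(u,E,g,h)$. For each $n$ there are a nonzero $a_n\in A$ and $P_n\in A[x_0,\dots,x_3]$ such that $a_nD_nF=P_n(u,E,g,h)$ and
$$\deg a_n\le2n\log(n+1),\qquad\deg P_n\le c(N+n),\qquad\log|P_n|\le H+c(N+n)+\deg a_n .$$

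*Proof.* Apply the Leibniz rule and Lemma 6.1. Since valuations are integers, the element $a_n=\prod_\wp\wp^{\lfloor n/(|\wp|-1)\rfloor}$ clears the denominators. The degrees of the primes of degree $d$ add up to at most $q^d$. So each $d\le\log(n+1)$ contributes at most $2n$ to $\deg a_n$, and larger $d$ contribute nothing. ∎

## 7. Analytic estimates

Write $\|F\|_k=\sup_{\Omega_k}|F|$ and $u_k(z)=u(\theta^kz)$. Then $u_k=u^{q^k}(1+O(u))$.

**Lemma 7.1.** If $F=P(u,E,g,h)$ with $P\in A[x_0,\dots,x_3]$, then $\log\|F\|_k\le\log|P|+2qk\deg P$ for all $k\ge1$.

*Proof.* For monic $a$ and $z\in\Omega_k$, we have $|u(az)|\le|a\,u(az)|\le1/|z|_i\le q^k$. By (b) and (d),
$$h=-Eg-(\theta^q-\theta)\sum_{a\text{ monic}}a\,u(az)^q .$$
This formula and the series in (b) bound each of $u,E,g,h$ by $q^{2qk}$ on $\Omega_k$. ∎

**Lemma 7.2 (Schwarz lemma).** Let $F=au^M+\cdots\in A[u,E,g,h]$ with $a\ne0$. If $k\ge1$ and $q^k\ge M$, then
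$$|a|\le\rho^{-1}\|F\|_k,\qquad|F(z)|\le\rho^{-1}\|F\|_k\,|u_k(z)|^{M/q^k}\quad(z\in\Omega_k).$$

*Proof.* The function $\Phi=F^{q^k}/u_k^M$ is holomorphic and $A$-periodic on $\Omega$. It tends to $a^{q^k}$ as $|z|_i\to\infty$. Consider
$$\prod_{b\in\theta^{-k}A/A}\big(T-\Phi(z+b)\big)=\sum_ic_i(z)\,T^{q^k-i}.$$
Each $c_i$ is $\theta^{-k}A$-periodic and bounded at infinity. By (e), it is given on $\Omega_k$ by a power series in $u_k$ converging for $|u_k|\le\rho$.

Put $R=\|F\|_k^{q^k}\rho^{-M}$. At the points of $\Omega_k$ where $|u_k|=\rho$, we have $|c_i|\le R^i$. By the maximum principle on a disc, this holds throughout $\Omega_k$. So the roots satisfy $|\Phi|\le R$ on $\Omega_k$, and in the limit $|a|^{q^k}\le R$. Take $q^k$-th roots and use $M\le q^k$. ∎

**Lemma 7.3.** Fix $z_0\in\Omega$. There are positive constants $\kappa,c,k_0$, depending only on $q$ and $z_0$, with the following property. Let $F\in A[u,E,g,h]$ be nonzero, of order $M$. Let $k\ge k_0$ satisfy $q^k\ge M$, and let $B=\max(q,\rho^{-1}\|F\|_k)$. Then for some $n\le c\log B$ we have $D_nF(z_0)\neq0$ and
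$$\big|\log|D_nF(z_0)|+\kappa M\big|\le c\log B .$$

*Proof.* Choose $k_0\ge1$ such that $z_0\in\Omega_{k_0}$ and $r:=|u_{k_0}(z_0)|<\rho$. Put $y=u_{k_0}$, $m=q^{k_0}$ and $\kappa=-(\log r)/m$. By (1) and Lemma 7.2,
$$|F(z)|\le B\,|y(z)|^{M/m}\qquad(z\in\Omega_{k_0}).\tag{7}$$

On $\Omega_{k_0}$, the product $G(z)=\prod_{b\in\theta^{-k_0}A/A}F(z+b)$ is a power series in $y$ converging for $|y|\le\rho$. Let $a$ be the leading coefficient of $F$. Since $u(z+b)=u(1+O(u))$, we have $G=y^MG_1(y)$ with $G_1(0)=a^m$.

Now $|G_1(0)|\ge1$ because $a\in A\setminus\{0\}$, and $|G_1|\le B^m$ by (7). Let $\alpha_i$ be the zeros of $G_1$ in the closed disc, repeated according to multiplicity. Weierstrass preparation gives
$$|G_1(y)|=|G_1(0)|\prod_i|1-y/\alpha_i|,\qquad\prod_i\frac\rho{|\alpha_i|}\le B^m .$$
So the number $n_0$ of zeros with $|\alpha_i|\le r$ is at most $m\log B/\log(\rho/r)$.

Fix a small closed disc $\mathcal D\subset\Omega_{k_0}$ around $z_0$, of radius $\sigma\in|C^\times|$, which $y$ maps isomorphically onto a disc of radius $\sigma'<r$. This choice is independent of $F$, and $|y|=r$ on $\mathcal D$.

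The supremum norm on $\mathcal D$ is multiplicative. The norm of $1-y/\alpha_i$ is $1$ if $|\alpha_i|>r$, and at least $\sigma'/r$ otherwise. Hence $\|G\|_{\mathcal D}\ge r^M(\sigma'/r)^{n_0}$. Bounding the other $m-1$ factors of $G$ by (7), we obtain
$$B^{1-m}(\sigma'/r)^{n_0}\,r^{M/m}\le\|F\|_{\mathcal D}\le B\,r^{M/m}.$$

Let $n$ be the number of zeros of $F$ in $\mathcal D$, with multiplicity. Then $n\le n_0$. By the Newton polygon, the $n$-th term of the Taylor series at $z_0$ attains the supremum norm:
$$\|F\|_{\mathcal D}=|D_nF(z_0)|\,(|\pi|\sigma)^n .$$
The lemma follows. ∎

## 8. Proof of Theorem 1 and Corollary 2

Fix $z_0\in\Omega$ and put $\omega=(u,E,g,h)(z_0)$. Constants may now depend on $q$ and $z_0$.

**Step 1: an auxiliary function.** For a large integer $N$, put
$$M_0=\lfloor N^4/48\rfloor,\qquad k=\lceil\log M_0\rceil,\qquad H=\lceil2qkN-\log\rho\rceil .$$
Thus $H=O(N\log N)$. Let $\mathcal W_m$ be the $\mathbb F_q$-vector space of polynomials $P\in A[x_0,\dots,x_3]$ with $\deg P\le N$, $\log|P|<H$ and $\operatorname{ord}P\ge m$.

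Let $m<M_0$ and $P\in\mathcal W_m$. The coefficient of $u^m$ in $P(u,E,g,h)$ is either zero or the leading coefficient. By Lemmas 7.1 and 7.2, it is an element of $A$ of degree less than $2H$. Therefore
$$\dim\mathcal W_{m+1}\ge\dim\mathcal W_m-2H .$$
Since $\dim\mathcal W_0=H\binom{N+4}4>2HM_0$, there is a nonzero $P\in\mathcal W_{M_0}$. By Theorem 3, the order $M$ of $F=P(u,E,g,h)$ satisfies
$$\lfloor N^4/48\rfloor\le M\le c(q)N^4 .$$

**Step 2: small nonzero values.** Apply Lemma 7.3 to $F$, now with $k=\max(k_0,\lceil\log M\rceil)$. Then $\log B=O(N\log N)$ by Lemma 7.1. We obtain $n=O(N\log N)$ with
$$\log|D_nF(z_0)|=-\kappa M+O(N\log N).$$

Put $\beta_N=a_nD_nF(z_0)$, with $a_n$ as in Corollary 6.2. Then $\beta_N$ is a polynomial over $\mathbb F_q$ in $\theta$ and $\omega$, of total degree $O(N\log^2N)$. Moreover there are constants $c_1,c_2>0$ such that, for all large $N$,
$$c_1N^4\le-\log|\beta_N|\le c_2N^4.\tag{8}$$

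**Step 3: counting.** Suppose that $\operatorname{trdeg}_KK(\omega)\le2$. Then the ring $\mathbb F_q[\theta,\omega]$ has dimension at most $3$. So the polynomials of total degree at most $D$ in $\theta$ and $\omega$ span an $\mathbb F_q$-subspace of $C$ of dimension $O(D^3)$.

Fix an integer $L\ge2$ so large that (8) holds for all $N\ge L$, and that $b:=\lfloor c_1L^4/c_2\rfloor$ exceeds $L^3$. Put $v_i=-\log|\beta_{L^i}|$ for $i\ge1$. By (8), $v_{i+1}\ge bv_i>0$, and hence $(b-1)\sum_{i'<i}v_{i'}<v_i$.

It follows that the $b^m$ products
$$\prod_{i=1}^m\beta_{L^i}^{\,j_i},\qquad0\le j_i<b,$$
have pairwise distinct nonzero absolute values. By the ultrametric inequality, they are linearly independent over $\mathbb F_q$. Each has total degree $O(L^mm^2)$ in $\theta$ and $\omega$, with a constant independent of $m$.

Thus $b^m=O(L^{3m}m^6)$ as $m\to\infty$. This contradicts $b>L^3$, and Theorem 1 is proved. ∎

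**Proof of Corollary 2.** Part 1 is immediate. For part 2, note that $g(z)$ is then algebraic over $K(h(z))$.

For part 3, choose a nonscalar $\gamma\in GL_2(\mathbb F_q)$ that fixes $\zeta$. Its bottom row $(c,d)$ has $c\ne0$, and $J=c\zeta+d$ satisfies $J^{q-1}\ne1$ and $\det\gamma=J^{q+1}$. By (a), $g(\zeta)=0$ and $\pi E(\zeta)\in\mathbb F_{q^2}^\times$.

Since $\Lambda_\zeta=\pi\,\mathbb F_{q^2}[\theta]$, fact (c) gives $-h(\zeta)^{q-1}=(\pi_2/\pi)^{q^2-1}$. So all four values at $\zeta$ are algebraic over $K(\pi,\exp_C(\zeta\pi),\pi_2)$. Now apply Theorem 1. ∎
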